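# A finiteness property of $p$-adic Banach–Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-Archimedean local field of residual characteristic $p$, and let $K$ be a compact open subgroup of $G$. We show that, up to a bounded power of $p$, the Hecke ring $\mathbf Z_p[K\backslash G/K]$ is a finite module over a finitely generated central subring. The same holds in every algebraic weight. The Banach–Hecke algebra of $(G,K)$ is therefore Noetherian and finite over an affinoid centre. We identify the affinoid by proving, for every $G$, that local integrality of an irreducible $p$-adic representation is equivalent to explicit inequalities on its cuspidal support.

---

Let $F$ be a non-Archimedean local field, of any characteristic, with prime element $\varpi$ and residue field of order $q$ and characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive $F$-group. We take coefficients in a finite extension $E\subset\overline{\mathbf Q}_p$ of $\mathbf Q_p$, with ring of integers $\mathfrak o$, and normalize the absolute value by $|p|=p^{-1}$. We fix a representation $\xi$ of $G$ over $E$. Either $\xi$ is trivial, or else $F/\mathbf Q_p$ is finite, $E$ contains the conjugates of $F$, and $\xi$ is an absolutely irreducible $\mathbf Q_p$-algebraic representation.

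Let $K$ be a compact open subgroup of $G$. The Hecke algebra $\mathcal H(K)=E[K\backslash G/K]$ has a basis of double cosets $T_g=[KgK]$. We choose a $K$-stable lattice in $\xi$ and write $\|g\|$ for the operator norm of $\xi(g^{-1})$. The elements $\sum\gamma_gT_g$ with $|\gamma_g|\,\|g\|\le1$ for all $g$ form an $\mathfrak o$-algebra $\mathcal H^\circ(K)$. For trivial $\xi$, this is $\mathfrak o[K\backslash G/K]$. The *Banach–Hecke algebra* is
$$\mathcal B(K)=\big(\varprojlim\mathcal H^\circ(K)/p^n\big)[1/p].$$
We call a finite-dimensional $\mathcal H(K)$-module *bounded* if $\mathcal H^\circ(K)$ acts on it by a bounded set of operators. An irreducible smooth $\overline{\mathbf Q}_p$-representation $\pi$ of $G$ is *locally integral* (in weight $\xi$) if $\pi^K$ is bounded for every $K$.

Let $\lambda$ be an $F$-rational cocharacter of $G$, with weight spaces $\mathfrak g_i$ in the Lie algebra. We set
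$$a_\lambda=\lambda(\varpi),\qquad d(\lambda)=q^{\sum_{i>0}i\dim\mathfrak g_i},$$
and let $r(\lambda)$ be the largest absolute value of an eigenvalue of $\xi(a_\lambda^{-1})$. We fix a square root of $q$ and use normalized parabolic induction $i_P^G$. Let $\sigma$ be an irreducible cuspidal $\overline{\mathbf Q}_p$-representation of a Levi subgroup $M$, with central character $\omega_\sigma$. Let $A_M$ be the maximal split central torus of $M$. We say that $(M,\sigma)$ is *small* if
$$|\omega_\sigma(a_\lambda)|\le d(\lambda)^{1/2}\,r(\lambda)\qquad\text{for all }\lambda\in X_*(A_M),$$
the right hand side being read as a real number. This depends only on the conjugacy class of $(M,\sigma)$.

**Main Theorem.** *Let $K$ be any compact open subgroup of $G$, and let $Z$ be the centre of $\mathcal H(K)$.*

1. *There is a finitely generated $\mathfrak o$-subalgebra $Z^\circ$ of $Z$ such that the ring $\Lambda=Z^\circ\mathcal H^\circ(K)$ is a finite $Z^\circ$-module and, for some integer $k$,*
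$$p^k\Lambda\subset\mathcal H^\circ(K)\subset\Lambda.$$
2. *If $\widehat Z^\circ$ is the $p$-adic completion of $Z^\circ$, then $\mathcal B(K)=\mathcal H(K)\otimes_{Z^\circ}\widehat Z^\circ$. This algebra is Noetherian and flat over $\mathcal H(K)$. It is a finite module over its centre, which is the affinoid algebra $Z\otimes_{Z^\circ}\widehat Z^\circ$.*
3. *Let $\pi$ be an irreducible smooth $\overline{\mathbf Q}_p$-representation of $G$ with $\pi^K\ne0$. The following are equivalent:*
   - (a) *$\pi$ is locally integral;*
   - (b) *$\pi^K$ is bounded;*
   - (c) *$Z^\circ$ acts on $\pi^K$ by integral scalars;*
   - (d) *the cuspidal support of $\pi$ is small.*

The Hecke operators on $\pi^K$ see only the exponents of $\pi$, and these may be a small part of the Weyl orbit of its cuspidal support. To control the rest of the orbit, one has to know the $p$-adic size of the points at which parabolic induction reduces. We obtain it from the other places of $\mathbf Q$. Congruences modulo almost all primes $\ell$ show that such a point has a rational power. It is a unit at each $\ell\neq p$, and unitarity bounds it at infinity. An averaging argument over a reflection group then takes us from corank one to the general case. A last, purely ring-theoretic, step converts this information about simple modules into the uniform bound of part (1).

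Over $\mathbf C$, finiteness of Hecke algebras over their centres is due to Bernstein [2]. Dat, Helm, Kurinczuk and Moss [8] proved it over $\mathbf Z_\ell$ for $\ell\ne p$, and deduced that $\ell$-adic integrality depends only on the cuspidal support. The Main Theorem supplies counterparts of both statements at $\ell=p$. At that prime, Schneider and Teitelbaum [12] introduced the algebras $\mathcal B(K)$, in a convention differing from ours by $g\mapsto g^{-1}$. They determined them for hyperspecial and Iwahori subgroups of split groups. Vignéras [17] proved finiteness for pro-$p$ Iwahori subgroups. Those results rest on explicit presentations. As far as we know, parts (1) and (2) at arbitrary level are new even for $\mathrm{GL}_n(F)$.

The problem treated in part (3) goes back to Dat [7]. For trivial $\xi$, he introduced locally integral representations, characterized them by their exponents, and classified them by means of his theory of $p$-tempered representations [6]. The idea of reading local integrality on the cuspidal support is his. The inequalities on exponents also appear in Emerton [9]. For $\mathrm{GL}_n$, Hu [10] showed that they amount to the existence of an admissible filtration, as predicted in [4]. To our knowledge, a criterion in terms of cuspidal support was previously available only for groups whose reducibility points had been computed. Our argument applies to every $G$ and every $p$, and uses no classification of cuspidal representations. It does use [8], at one place (3.3). We do not address the existence of $G$-invariant norms, for which local integrality is only a necessary condition (6.5).

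## 1. Hecke operators and exponents

We relate the size of Hecke operators to Jacquet modules. The arguments adapt those of Bernstein [1], Casselman [5] and Dat [7]. In this section only, $E$ may also be a finite extension of $\mathbf Q_\ell$ with $\ell\ne p$, in which case $\xi$ is trivial.

### 1.1

We view all Hecke algebras inside the algebra of compactly supported, locally constant measures on $G$. Let $e_K$ be the idempotent attached to $K$, and put $\deg_K(g)=(K:K\cap gKg^{-1})$. Then $T_g=\deg_K(g)\,e_Kge_K$. A subset of $\mathcal H(K)$ is *bounded* if a non-zero scalar multiple of it lies in $\mathcal H^\circ(K)$. This does not depend on the lattice in $\xi$.

If $K'\subset K$, then $(K{:}K')T_g$ is the sum of the $K'$-double cosets contained in $KgK$. So a subset of $\mathcal H(K)$ is bounded if and only if it is bounded in $\mathcal H(K')$.

Fix a maximal split torus $A_0$, with Weyl group $W$, and a minimal parabolic subgroup containing it. Let $X^+\subset X_*(A_0)$ be the monoid of dominant cocharacters, and let $S$ be a finite generating set of $X^+$. A cocharacter $\lambda$ defines a parabolic subgroup $P_\lambda=M_\lambda N_\lambda$, where $M_\lambda$ centralizes $\lambda$ and $N_\lambda$ has Lie algebra $\bigoplus_{i>0}\mathfrak g_i$. Its modulus character satisfies $\delta_{P_\lambda}(a_\lambda)=d(\lambda)^{-1}$.

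The functions $d$ and $r$ are invariant under conjugation. The operators $\xi(a_\lambda)$, $\lambda\in X_*(A_0)$, are simultaneously diagonalizable. On $X_*(A_0)$, therefore, $\log r$ is the maximum of finitely many linear forms, and $\|a_\lambda\|/r(\lambda)$ lies between two positive constants. On $X^+$ the maximum is attained at the highest weight, so $r$, like $d$, is multiplicative on $X^+$. It takes values in $|E^\times|$.

Let $K_0$ be the maximal compact subgroup attached to a special vertex in the apartment of $A_0$. It contains representatives of $W$, and $G=PK_0$ for every parabolic subgroup $P$. By a *congruence subgroup* we mean a principal congruence subgroup of $K_0$, of positive level, for its Bruhat–Tits model. These groups $K$ are normal in $K_0$ and form a basis of neighbourhoods of $1$. If $P=MN$ with $M\supset A_0$, they satisfy
$$K=(K\cap N)(K\cap M)(K\cap\overline N).$$
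If $\lambda\in X_*(A_M)$ is non-negative on the roots in $N$, then $a_\lambda$ conjugates $K\cap N$ into itself, and $a_\lambda^{-1}$ does the same for $K\cap\overline N$. Consequently
$$\deg_K(a_\lambda)=d(\lambda),\qquad e_Ka_\lambda e_K=e_{K\cap N}\,a_\lambda e_K.\tag{1.1.1}$$
Writing $T_\lambda=T_{a_\lambda}$, we also have $T_\lambda T_{\lambda'}=T_{\lambda+\lambda'}$ for $\lambda,\lambda'\in X^+$.

For $\lambda\in S$, choose $c_\lambda\in E$ with $|c_\lambda|=r(\lambda)^{-1}$. For a congruence subgroup $K$, put
$$\theta_\lambda=c_\lambda T_\lambda,\qquad\mathcal A(K)=\mathfrak o[\theta_\lambda:\lambda\in S].$$
The monomials in the $\theta_\lambda$ have the form $cT_{\lambda'}$ with $|c|=r(\lambda')^{-1}$, and every $\lambda'\in X^+$ occurs. In particular, $\mathcal A(K)$ is a bounded commutative subring of $\mathcal H(K)$.

### 1.2

**Proposition.** *Let $K$ be a compact open subgroup of $G$. There exist a congruence subgroup $K'\subset K$ and finitely many $x_i,y_j\in\mathcal H(K')$ such that*
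$$\mathcal H^\circ(K)\subset\sum_{i,j}x_i\,\mathcal A(K')\,y_j.$$

*Proof.* By the Cartan decomposition, there is a compact set $C\ni1$ such that each $g\in G$ has the form $ca_\lambda c'$, with $c,c'\in C$ and $\lambda\in X^+$. The groups $K_1=c^{-1}Kc$ and $K_2=c'Kc'^{-1}$ are finite in number. Choose $K'$ inside all of them. Then
$$T_g=\frac{\deg_K(g)}{d(\lambda)}\,(e_Kc)\,T_\lambda\,(c'e_K),$$
where $T_\lambda$ is formed at level $K'$. The factors $e_Kc$ and $c'e_K$ range over a finite subset of $\mathcal H(K')$.

The group $K\cap gKg^{-1}$ is conjugate to $K_1\cap a_\lambda K_2a_\lambda^{-1}$, which contains $K'\cap a_\lambda K'a_\lambda^{-1}$ with index at most $(K_1{:}K')(K_2{:}K')$. So $\deg_K(g)/d(\lambda)$ takes only finitely many values. Finally, $\|g\|/r(\lambda)$ lies between two positive constants. The result follows on taking the $x_i$ to be suitable scalar multiples of the $e_Kc$. ∎

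### 1.3

The next result is algebraic, and holds equally for complex representations. We write $\pi_P$ for the normalized Jacquet module.

**Proposition.** *Let $K$ be a congruence subgroup, and let $\pi$ be irreducible with cuspidal support $(M,\sigma)$.*

1. *Let $\lambda\in X^+$. Every non-zero eigenvalue of $T_\lambda$ on $\pi^K$ has the form $d(\lambda)^{1/2}t$, where $t$ is an eigenvalue of $a_\lambda$ on $\pi_{P_\lambda}$.*
2. *Every eigenvalue of $a_\lambda$ on $\pi_{P_\lambda}$ has the form $\omega_\sigma(a_{\lambda'})$, where $\lambda'\in X_*(A_M)$ is $G$-conjugate to $\lambda$.*
3. *Suppose that $\pi^K\neq0$, that $M\supset A_0$, and that $\pi$ embeds in $i_Q^G\sigma$, where $Q=MN$. If $\lambda\in X_*(A_M)$ is non-negative on the roots in $N$, then $d(\lambda)^{1/2}\omega_\sigma(a_\lambda)$ is an eigenvalue of $T_\lambda$ on $\pi^K$.*

*Proof.* By (1.1.1), the natural map $\pi^K\to\pi_{P_\lambda}$ carries $T_\lambda$ to $d(\lambda)^{1/2}a_\lambda$. Put $N^{(n)}=a_\lambda^{-n}(K\cap N_\lambda)a_\lambda^n$. These groups exhaust $N_\lambda$, and $T_\lambda^nv=d(\lambda)^na_\lambda^ne_{N^{(n)}}v$ for $v\in\pi^K$. So $T_\lambda$ is nilpotent on the kernel of the map, which proves (1).

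By the geometric lemma [3], the cuspidal support of an irreducible subquotient of $\pi_{P_\lambda}$ is $G$-conjugate to $(M,\sigma)$. Since $\lambda$ is central in $M_\lambda$, we get (2).

In (3), the space $\pi^K$ is stable under $K_0$, and $G=QK_0$. So the evaluation map $f\mapsto f(1)$ is non-zero on $\pi^K$. By (1.1.1),
$$(T_\lambda f)(1)=d(\lambda)f(a_\lambda)=d(\lambda)^{1/2}\omega_\sigma(a_\lambda)f(1).$$
Thus $T_\lambda$ acts by the stated scalar on a non-zero quotient of $\pi^K$. ∎

**Corollary.** *Suppose that $|d(\lambda)^{1/2}t|\le r(\lambda)$ for every $\lambda\in S$ and every eigenvalue $t$ of $a_\lambda$ on $\pi_{P_\lambda}$. Then $\pi^K$ is bounded for every compact open subgroup $K$.*

*Proof.* Take $K'$ as in 1.2. The commuting operators $\theta_\lambda$ have integral eigenvalues on $\pi^{K'}$. By the Cayley–Hamilton theorem, they generate a bounded ring of operators. We apply 1.2 Proposition. ∎

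## 2. A congruence for traces

We adapt to Hecke algebras the method by which Zalesskii [19] proved that the trace of an idempotent in a group algebra is rational.

### 2.1

Let $K$ be a compact open subgroup of $G$ and $R$ a commutative ring. For $f\in R[K\backslash G/K]$, let $\tau(f)\in R$ be the coefficient of $T_1$ in $f$.

**Proposition.** *For all but finitely many primes $\ell$, we have $\tau(f^\ell)\equiv\tau(f)^\ell\pmod{\ell R}$ for all $R$ and all $f$.*

*Proof.* Embed $G$ in some $\mathrm{GL}_n(F)$, and let $\ell$ be prime to $p\,|\mathrm{GL}_n(\mathbf F_q)|$. Then $\ell$ does not divide the pro-order of any compact subgroup of $G$.

The number $\tau(T_gT_h)$ is $\deg_K(g)$ if $KhK=Kg^{-1}K$, and is zero otherwise. Since $G$ is unimodular, $\tau$ vanishes on commutators. The $\ell$-th power map is additive modulo $\ell$ and commutators. So it is enough to show that $\ell$ divides $\tau(T_g^\ell)$ when $g\notin K$.

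Consider the families $y=(y_i)_{i\in\mathbf Z/\ell}$ in $G/K$ with $y_i^{-1}y_{i+1}=KgK$ for all $i$. The integer $\tau(T_g^\ell)$ counts those with $y_0=K$. The group $G$ has finitely many orbits on the set of all such families. The orbit of $y$ contributes $\operatorname{vol}(K)/\operatorname{vol}(G_y)$ to the count, where $G_y$ is the stabilizer. Rotation of indices permutes the orbits and preserves their contributions. It remains to check that it fixes no orbit.

Suppose $\gamma\in G$ satisfies $\gamma y_i=y_{i+1}$ for all $i$. Then $\gamma$ normalizes $G_y$ and $\gamma^\ell\in G_y$, while $\gamma\notin G_y$ because $y_0\ne y_1$. So $G_y$ has index $\ell$ in the compact group $\langle\gamma\rangle G_y$, contrary to the choice of $\ell$. ∎

### 2.2

**Lemma.** *Let $R$ be a finitely generated subring of $\mathbf C$, and let $x\in R$. If $x^\ell\equiv x\pmod{\ell R}$ for almost all primes $\ell$, then $x\in\mathbf Q$.*

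*Proof.* Let $\phi:R\to\overline{\mathbf Q}$ be a homomorphism. Its image lies in a finite Galois extension of $\mathbf Q$ and is integral at almost all primes. By the hypothesis and the Chebotarev density theorem, each conjugate of $\phi(x)$ is congruent to $\phi(x)$ modulo infinitely many primes. So $\phi(x)\in\mathbf Q$.

If $x$ were transcendental, Chevalley's theorem would show that all but finitely many algebraic numbers occur as $\phi(x)$. So $x$ is algebraic. Some $\phi$ exists by the Nullstellensatz, and $x$ is conjugate to the rational number $\phi(x)$. ∎

## 3. Reducibility in corank one

In this section, $P=MN$ is a maximal proper parabolic subgroup of $G$, with $M\supset A_0$, and $\sigma$ is an irreducible cuspidal representation of $M$ such that $i_P^G\sigma$ is reducible. We bound $\omega_\sigma$ at $p$. The coefficients are complex until 3.5.

### 3.1

We recall the classical theory, from [5] §§6.6, 7.1, [13] §5.4 and [14] §1. We use the formulation of the $\mu$-function given in [15] §1.

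The group $N_G(M)/M$ has order two. Its non-trivial element $s$ carries $P$ to the opposite parabolic subgroup, and acts on $X_*(A_M)\otimes\mathbf R$ as a reflection fixing $X_*(A_G)$. The representation $i_P^G\sigma$ has two composition factors $\pi_1,\pi_2$, with $(\pi_1)_P\cong\sigma$ and $(\pi_2)_P\cong s\sigma$.

Fix $\lambda\in X_*(A_M)$ with $s\lambda=-\lambda$ and $P_\lambda=P$, and set
$$t=\omega_\sigma(a_\lambda).$$
Unramified characters of $G$ are trivial on $a_\lambda$. Twisting by one, we assume that $\omega_\sigma$ has finite order on $A_G$. If $\sigma$ is unitary, then $s\sigma\cong\sigma$, whence $t=\pm1$. In 3.2–3.4 we assume that $\sigma$ is not unitary.

In that case $\sigma$ is a pole of Harish-Chandra's function $\mu$ on the set $\mathcal O$ of unramified twists of $\sigma$. Among the non-unitary members of $\mathcal O$ which are unitary on $A_G$, the poles are exactly the points of reducibility. The function $\mu$ has the following form.

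Let $M^1$ and $G^1$ be the subgroups of $M$ and $G$ generated by their compact subgroups. There is a unitary $\sigma_0\in\mathcal O$ with $s\sigma_0\cong\sigma_0$, and a non-trivial element $h$ of the infinite cyclic group $(M\cap G^1)/M^1$, such that $X(\sigma_0\otimes\chi)=\chi(h)$ is a well-defined function on $\mathcal O$ and
$$\mu=c\,\frac{(1-X)(1-X^{-1})}{(1-uX)(1-uX^{-1})}\cdot\frac{(1+X)(1+X^{-1})}{(1+vX)(1+vX^{-1})}.\tag{3.1.1}$$
Here $c>0$ and $0<u,v\le1$. The element $s$ carries $X$ to $X^{-1}$. If $\sigma_1\in\mathcal O$ is unitary and $\mu(\sigma_1)=0$, then $s\sigma_1\cong\sigma_1$ and $i_P^G\sigma_1$ is irreducible.

Lusztig's conjecture on Hecke algebra parameters predicts that $u^2$ and $v^2$ are powers of $q$, and Solleveld [15] verified this for most groups. We need only the weaker statements 3.2 and 3.3, but we need them for all $G$.

### 3.2

**Proposition.** *The numbers $u^2$ and $v^2$ are rational. Consequently $t^n\in\mathbf Q$ for some $n\ge1$.*

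*Proof.* Put $x_1=u$ and $x_2=-v$, and let $I$ be the set of $i$ with $x_i\ne\pm1$. The poles of $\mu$ are given by $X=x_i^{\pm1}$, $i\in I$. A Laurent polynomial $z$ with $z(X)=z(X^{-1})$ defines an element of the Bernstein centre [2], which we take to be zero outside the component of $(M,\sigma)$.

Choose $K$ with $(i_P^G\sigma)^K\neq0$. The Plancherel formula ([18] Théorème VIII.1.1) gives constants $D>0$ and $m_i$, independent of $z$, such that
$$\tau(ze_K)=\frac D{2\pi\sqrt{-1}}\oint z(X)\,\mu(X)\,\frac{dX}X+\sum_{i\in I}m_i\,z(x_i),\tag{3.2.1}$$
the integral being over the unit circle. Indeed, only the Levi subgroups $M$ and $G$ contribute. For $M$, one integrates over the unitary members $\sigma'$ of $\mathcal O$. The dimension of $(i_P^G\sigma')^K$ is constant, and $X$ carries Haar measure to Haar measure. For $G$, there are finitely many square-integrable representations in the component, up to unramified twist. Their cuspidal supports are poles of $\mu$, and $X$ is unchanged by unramified characters of $G$.

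Let $b_0,b_1,b_2$ be the residues of $D\mu\,dX/X$ at $0,x_1,x_2$. Let $\varepsilon$ be the central element given by $z=1$, and put $z_n=X^n+X^{-n}$ for $n\ge1$. Since $\mu(X)=\mu(X^{-1})$, formula (3.2.1) yields
$$\tau(\varepsilon e_K)=b_0+\sum_{i\in I}(b_i+m_i),\qquad\tau(z_ne_K)=\sum_{i\in I}\big((2b_i+m_i)\,x_i^n+m_i\,x_i^{-n}\big).$$
Write the second sum as $\sum_yA_yy^n$, where $y$ runs over the distinct numbers $x_i^{\pm1}$, $i\in I$.

Let $R\subset\mathbf C$ be the ring generated by the $A_y$, the $y$, the inverses of the non-zero differences $y-y'$, and the coefficients of $\varepsilon e_K$ and $z_1e_K$. We have $\varepsilon^\ell=\varepsilon$, and $z_n^\ell\equiv z_{n\ell}$ modulo $\ell$ in $\mathbf Z[X+X^{-1}]$. For almost all $\ell$, 2.1 Proposition therefore gives
$$\tau(\varepsilon e_K)^\ell\equiv\tau(\varepsilon e_K),\qquad\sum_y(A_y^\ell-A_y)\,y^{n\ell}\equiv0\quad(n\ge1),$$
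modulo $\ell R$. The elements $y^\ell$ and $y^\ell-y'^\ell\equiv(y-y')^\ell$ are units modulo $\ell R$. By Vandermonde's determinant, $A_y^\ell\equiv A_y$.

By 2.2 Lemma, the $A_y$ and $\tau(\varepsilon e_K)$ are rational. So are the $m_i$, and then $b_1$, $b_2$ and $b_0$.

Now (3.1.1) may be rewritten as
$$\mu=\frac{-c\,(1-X^2)^2}{(1-uX)(1+vX)(X-u)(X+v)}.$$
This gives $b_0=Dc/uv\neq 0$ and
$$-\frac{b_1}{b_0}=\frac{v(1-u^2)}{(1+uv)(u+v)},\qquad-\frac{b_2}{b_0}=\frac{u(1-v^2)}{(1+uv)(u+v)},$$
including when $u$ or $v$ is $1$. The sum and the difference of these two rational numbers are
$$\frac{1-uv}{1+uv},\qquad\frac{v-u}{v+u}.$$
So $uv$ and $u/v$ are rational, which proves the first assertion.

Finally, $X(\sigma)^2$ is one of $u^{\pm2},v^{\pm2}$. A positive power of $a_\lambda$ is a power of $h$ modulo $M^1$, and $\omega_{\sigma_0}(a_\lambda)=\pm1$. The second assertion follows. ∎

### 3.3

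We use the following theorem, which is Corollary 1.6 of [8].

*For $\ell\ne p$, an irreducible smooth $\overline{\mathbf Q}_\ell$-representation of $G$ admits an admissible $G$-stable lattice if and only if its cuspidal support does.*

The passage from integrality to reducibility points is in the spirit of [6].

**Proposition.** *Some positive power of $t$ is an integral power of $p$.*

*Proof.* By 3.2, it is enough to show that the rational number $t^n$ is a unit at each prime $\ell\ne p$. We transport the representations to $\overline{\mathbf Q}_\ell$ by a field isomorphism. If $t$ is not a unit, then $a_\lambda$ acts on $\pi_P$ by a scalar of absolute value less than $1$, for $\pi$ equal to one of $\pi_1,\pi_2$.

Let $\lambda'$ be a cocharacter with $\pi_{P_{\lambda'}}\ne0$. Then $P_{\lambda'}$ is $G$ or is conjugate to $P$. After conjugation, a positive multiple of $\lambda'$ is the sum of a non-negative multiple of $\lambda$ and a cocharacter of $A_G$. So the eigenvalue of $a_{\lambda'}$ on $\pi_{P_{\lambda'}}$ is integral.

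By 1.3 Corollary, each $\pi^K$ is bounded. When $K$ is a pro-$p$ group, $\deg_K(g)$ is an $\ell$-adic unit. So the matrix coefficients of $\pi$ are bounded functions on $G$.

Take a model of $\pi$ over a finite extension of $\mathbf Q_\ell$, and a non-zero smooth linear form $\phi$ on it. The vectors $x$ with $|\phi(gx)|\le1$ for all $g\in G$ form an admissible $G$-stable lattice. By the theorem quoted, $\sigma$ has a stable lattice. So $t$ is a unit, which is a contradiction. ∎

### 3.4

The Archimedean bound is classical (cf. [14]). We recall the argument, writing $|\cdot|_\infty$ for the complex absolute value.

**Lemma.** *We have $d(\lambda)^{-1/2}\le|t|_\infty\le d(\lambda)^{1/2}$.*

*Proof.* Write $\sigma=\sigma_1\otimes\chi$, with $\sigma_1$ unitary and $\chi$ a positive unramified character. Then $\chi$ is trivial on $A_G$, so $s\chi=\chi^{-1}$. Since $\sigma$ is a pole of $\mu$, formula (3.1.1) shows that $\mu(\sigma_1)=0$, and that $\sigma_1\otimes\chi^x$ is not a pole for $0\le x<1$.

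For these $x$, the representations $i_P^G(\sigma_1\otimes\chi^x)$ are irreducible and Hermitian. They are unitary at $x=0$, and so form a complementary series. The composition factors $\pi_1,\pi_2$ at its end point are therefore unitarizable [16].

Let $K$ be a sufficiently small congruence subgroup. On a unitary representation, $T_\lambda$ has norm at most $d(\lambda)$. By 1.3 Proposition (3), it has the eigenvalue $d(\lambda)^{1/2}t$ on $\pi_1^K$ and the eigenvalue $d(\lambda)^{1/2}t^{-1}$ on $\pi_2^K$. ∎

### 3.5

We return to $p$-adic coefficients.

**Proposition.** *Let $\sigma$ be an irreducible cuspidal $\overline{\mathbf Q}_p$-representation of $M$ such that $i_P^G\sigma$ is reducible. If $\lambda\in X_*(A_M)$ satisfies $s\lambda=-\lambda$, then $|\omega_\sigma(a_\lambda)|\le d(\lambda)^{1/2}$.*

*Proof.* Identify $\overline{\mathbf Q}_p$ with $\mathbf C$ as a field. The cocharacter $\lambda$ is zero or, up to sign, is as in 3.1. If $t=\pm1$ there is nothing to prove. Otherwise 3.3 gives $|t|=|t|_\infty^{-1}$, and 3.4 bounds both $|t|$ and $|t^{-1}|$. ∎

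## 4. The cuspidal support

We show that the eigenvalues of finitely many Hecke operators control the whole cuspidal support.

### 4.1

Let $\Gamma$ be a finite group of automorphisms of a finite-dimensional real vector space $\mathfrak a$, generated by a set $\Sigma$ of reflections. Let $\mathcal T$ be the set of $\Gamma$-conjugates of elements of $\Sigma$. Suppose given functions $h_t:\mathfrak a\to\mathbf R_{\ge0}$, for $t\in\mathcal T$, such that $h_{wtw^{-1}}(wx)=h_t(x)$ for $w\in\Gamma$. For $x\in\mathfrak a$, let $\bar x$ be the average of the $wx$, $w\in\Gamma$.

**Lemma.** *Let $\nu$ be a linear form on $\mathfrak a$ such that $\nu(x-sx)\le2h_s(x)$ for all $s\in\Sigma$ and $x\in\mathfrak a$. Then*
$$\nu(x-\bar x)\le\sum_{t\in\mathcal T}h_t(x),\qquad x\in\mathfrak a.$$

*Proof.* Let $l$ be word length with respect to $\Sigma$, which need not be a Coxeter generating set. Take a shortest expression $w=s_1\cdots s_k$, and put $w_i=s_{i+1}\cdots s_k$ and $t_i=w_i^{-1}s_iw_i$. Then
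$$\nu(x-wx)=\sum_i\nu(w_ix-s_iw_ix)\le2\sum_ih_{s_i}(w_ix)=2\sum_ih_{t_i}(x).$$
The element $wt_i$ is obtained by deleting $s_i$ from the expression, so $l(wt_i)<l(w)$. For $i<j$, the element $wt_it_j$ is obtained by deleting both $s_i$ and $s_j$, so $t_i\ne t_j$. Therefore
$$\nu(x-wx)\le2\sum_{t\in\mathcal T,\ l(wt)<l(w)}h_t(x).$$
For a given $t$, the condition $l(wt)<l(w)$ holds for at most one member of each pair $\{w,wt\}$. Averaging over $w$ gives the result. ∎

### 4.2

**Proposition.** *Let $K$ be a congruence subgroup, and let $\pi$ be an irreducible smooth $\overline{\mathbf Q}_p$-representation with $\pi^K\ne0$. If the operators $\theta_\lambda$, $\lambda\in S$, have integral eigenvalues on $\pi^K$, then the cuspidal support of $\pi$ is small.*

*Proof.* By multiplicativity on $X^+$ and conjugation by $K_0$, the eigenvalues of $T_\lambda$ on $\pi^K$ have absolute value at most $r(\lambda)$, for every $\lambda\in X_*(A_0)$.

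Embed $\pi$ in $i_P^G\sigma$, where $\sigma$ is cuspidal and $P$ has Levi component $M\supset A_0$. Put $\mathfrak a=X_*(A_M)\otimes\mathbf R$. The functions
$$\nu(\lambda)=\log|\omega_\sigma(a_\lambda)|,\qquad h(\lambda)=\tfrac12\log d(\lambda),\qquad\varphi(\lambda)=\log r(\lambda)$$
extend to continuous, positively homogeneous functions on $\mathfrak a$. The first is linear. The other two are convex and invariant under $N_G(M)$. We have to prove that $\nu\le h+\varphi$.

The roots $\alpha$ of $A_M$, with multiplicities $n_\alpha$, cut out a finite set of hyperplanes $Y$ in $\mathfrak a$. The chambers correspond to the parabolic subgroups with Levi component $M$. We have $h=\sum_Yh_Y$, where
$$h_Y(x)=\tfrac14\log q\sum_{\ker\alpha=Y}n_\alpha\,|\langle\alpha,x\rangle|_\infty.$$
Each $Y$ determines a Levi subgroup $M_Y$ in which $M$ is a maximal proper Levi subgroup, and $h_Y$ is the analogue of $h$ for $M_Y$. The two representations of $M_Y$ parabolically induced from $\sigma$ have the same composition factors. Call $Y$ *singular* if they are reducible.

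For singular $Y$, 3.1 provides a reflection $s_Y\in N_{M_Y}(M)/M$ fixing $Y$. We apply 3.5 Proposition to $M_Y$ and the cocharacters $\lambda-s_Y\lambda$. By homogeneity and continuity, we obtain
$$\nu(x-s_Yx)\le h_Y(x-s_Yx)=2h_Y(x),\qquad x\in\mathfrak a.\tag{4.2.1}$$

Let $\mathfrak b$ be the intersection of the singular hyperplanes, with $\mathfrak b=\mathfrak a$ if there are none. We claim that
$$\nu(x)\le h(x)+\varphi(x),\qquad x\in\mathfrak b.\tag{4.2.2}$$
Since $\mathfrak b$ is a rational subspace, it is enough to treat a cocharacter $\lambda\in\mathfrak b$. Take $y$ in the chamber of $P$. For small $\epsilon>0$, the point $\lambda+\epsilon y$ lies in a chamber whose closure contains $\lambda$. Let $Q$ be the corresponding parabolic subgroup. No singular hyperplane separates $P$ from $Q$, so a minimal gallery between them crosses only non-singular hyperplanes.

If $Y$ is not singular, the two induced representations of $M_Y$ are isomorphic. By transitivity of induction, crossing $Y$ does not change the induced representation of $G$. So $\pi$ embeds in $i_Q^G\sigma$. By 1.3 Proposition (3), $|d(\lambda)^{1/2}\omega_\sigma(a_\lambda)|\le r(\lambda)$. As $|d(\lambda)|=d(\lambda)^{-1}$, this is (4.2.2).

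Let $\Gamma$ be the group generated by the $s_Y$ for singular $Y$. The reflections conjugate in $\Gamma$ to some $s_Y$ correspond bijectively to the $\Gamma$-translates of the singular hyperplanes. Let $h'$ be the sum of the $h_Y$ over these translates. Then $h'$ vanishes on $\mathfrak b$, and $\psi=(h-h')+\varphi$ is convex and $\Gamma$-invariant.

For $x\in\mathfrak a$, the average $\bar x$ lies in $\mathfrak b$. By (4.2.2) and convexity,
$$\nu(\bar x)\le\psi(\bar x)\le\psi(x).$$
By (4.2.1) and 4.1 Lemma, $\nu(x-\bar x)\le h'(x)$. Adding these inequalities, we get $\nu(x)\le h(x)+\varphi(x)$. ∎

## 5. Comparison of integral forms

The group $G$ plays no part in this section. We give a criterion, in terms of simple modules, for two integral forms of an algebra to be commensurable. We write $\overline{\mathbf Z}_p$ for the ring of integers of $\overline{\mathbf Q}_p$.

### 5.1

The following fact is standard.

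**Lemma.** *Let $C$ be an integral domain, containing $\mathfrak o$ and finitely generated over it, and let $z\in C[1/p]$. If $|\phi(z)|\le1$ for every $\mathfrak o$-homomorphism $\phi:C\to\overline{\mathbf Z}_p$, then $z$ is integral over $C$.*

*Proof.* Otherwise $z^{-1}$ lies in a maximal ideal $\mathfrak m$ of $D=C[z^{-1}]$. Since $p^kz\in C$ for some $k$, we have $p\in\mathfrak m$. Choose a prime $\mathfrak q\subset\mathfrak m$, maximal among those not containing $p$. The local domain $D_\mathfrak m/\mathfrak qD_\mathfrak m$ has dimension one and finite residue field. Its completion is therefore a finite free $\mathfrak o$-module, and admits a local homomorphism to $\overline{\mathbf Z}_p$. The resulting $\phi$ has $|\phi(z)|>1$. ∎

### 5.2

Let $H$ be an $E$-algebra, and let $R\subset\Lambda$ be $\mathfrak o$-subalgebras with $R[1/p]=H$. We call a subset of $H$ *bounded* if it lies in $p^{-k}R$ for some $k$. Suppose that $\Lambda$ is a finite module over a finitely generated central $\mathfrak o$-subalgebra $Z^\circ$.

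**Proposition.** *Let $\theta_1,\dots,\theta_n\in H$ generate a bounded $\mathfrak o$-algebra $A$. Suppose that $Z^\circ$ acts by integral scalars on every simple $H\otimes_E\overline{\mathbf Q}_p$-module on which the $\theta_i$ have integral eigenvalues. Then $\Lambda$ is bounded.*

*Proof.* The ring $H$ is Noetherian, and the hypotheses pass to its quotients. So we may assume that $H\neq0$ and that the conclusion holds in $H/J$ for every non-zero two-sided ideal $J$. Since $R\subset\Lambda$, this means that
$$p^k\Lambda\subset R+(J\cap\Lambda)\tag{5.2.1}$$
for some $k$ depending on $J$. It is therefore enough to find one $J\ne0$ with $J\cap\Lambda$ bounded.

Suppose first that $J_1J_2=0$ for non-zero ideals $J_1,J_2$. Write $J_2\cap\Lambda=\sum\Lambda x_i$, with finitely many $x_i$. By (5.2.1) for $J_1$, we have $p^k\Lambda x_i\subset Rx_i$. So $J_2\cap\Lambda$ is bounded.

We may now assume that $H$ is prime. The set
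$$J=\{x\in H:Z^\circ x\text{ is bounded}\}$$
is a two-sided ideal. The $Z^\circ$-module $J\cap\Lambda$ is finitely generated, and hence bounded. We show that $J\ne0$.

Let $L$ be the field of fractions of the centre of $H$. Then $H$ embeds in the central simple $L$-algebra $Q=HL$, of dimension $m$ say. Let $\chi_i\in L[Y]$ be the characteristic polynomial of left multiplication by $\theta_i$ on $Q$. Choose generators $z_j$ of $Z^\circ$, and an integer $e$ with all $p^ez_j\in R$. Let $C\subset L$ be the $\mathfrak o$-algebra generated by the $p^ez_j$ and the coefficients of the $\chi_i$. Thus $Z^\circ\subset C[1/p]$.

Let $\phi:C\to\overline{\mathbf Z}_p$ be an $\mathfrak o$-homomorphism. The subring $HC$ of $Q$ is a finite faithful $C[1/p]$-module. So $HC\otimes_{C,\phi}\overline{\mathbf Q}_p$ is a non-zero quotient of $H\otimes_E\overline{\mathbf Q}_p$. Let $V$ be a simple module over it. On $V$, the element $\theta_i$ is annihilated by the monic polynomial $\phi(\chi_i)\in\overline{\mathbf Z}_p[Y]$, and $Z^\circ$ acts through $\phi$. By hypothesis, $\phi(Z^\circ)\subset\overline{\mathbf Z}_p$.

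By 5.1 Lemma, $CZ^\circ$ is a finite $C$-submodule of $C[1/p]$. Hence $p^kZ^\circ\subset C$ for some $k$. It remains to find a non-zero $x\in H$ such that $Cx$ is a bounded subset of $H$.

For this we use Razmyslov's device from the theory of trace rings (cf. [11] §13.9). For $y_0,\dots,y_m\in R$, consider
$$f(x_1,\dots,x_m)=\sum_{w\in\mathfrak S_m}\operatorname{sgn}(w)\,y_0x_{w(1)}y_1\cdots x_{w(m)}y_m.$$
We can choose the $y_i$ so that $f$ is not identically zero on $Q^m$. Indeed, $R$ spans $Q$ over $L$, so by multilinearity it is enough to check this in a matrix algebra of dimension $m$. There we take the $x_i$ to be the $m$ matrix units, and the $y_i$ to be matrix units for which only the term $w=1$ survives.

The map $f$ is $L$-multilinear and alternating in $m=\dim_LQ$ variables, so
$$f\big((Y-\theta_i)x_1,\dots,(Y-\theta_i)x_m\big)=\chi_i(Y)\,f(x_1,\dots,x_m).\tag{5.2.2}$$
Let $U$ be the $\mathfrak o$-span of the values of $f$ on $(AR)^m$. This is a non-zero bounded subset of $H$. Comparing coefficients of $Y$ in (5.2.2), we see that $U$ is stable under multiplication by the coefficients of the $\chi_i$. It is also stable under the central elements $p^ez_j$ of $R$. So $CU\subset U$, and any non-zero $x\in U$ has the required property. ∎

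## 6. Main Theorem

We construct the ring $Z^\circ$ and prove the three assertions.

### 6.1

By [2], the Bernstein centre $\mathfrak z$ of $G$ over $\overline{\mathbf Q}_p$ is the ring of functions on cuspidal supports which are regular on each component. For $z\in\mathfrak z$, the element $ze_K$ is central in $\mathcal H(K)\otimes_E\overline{\mathbf Q}_p$.

Let $\lambda\in S$ and let $(M,\sigma)$ be a cuspidal pair. Let $\Omega$ be the set of $\lambda'\in X_*(A_M)$ which are $G$-conjugate to $\lambda$. It has at most $|W|$ elements. We define
$$f_\lambda(Y;M,\sigma)=Y^{1+|W|-|\Omega|}\prod_{\lambda'\in\Omega}\big(Y-c_\lambda\,d(\lambda)^{1/2}\,\omega_\sigma(a_{\lambda'})\big).$$
This depends only on the conjugacy class of $(M,\sigma)$, and varies regularly under unramified twisting. So it defines a monic polynomial $f_\lambda\in\mathfrak z[Y]$. Let $\mathfrak z^\circ$ be the $\mathfrak o$-algebra generated by the coefficients of the $f_\lambda$, $\lambda\in S$.

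If $P$ has Levi component $M$, then $d(\lambda')^{1/2}\omega_\sigma(a_{\lambda'})$ is an integral power of $q$ times $(\delta_P^{1/2}\omega_\sigma)(a_{\lambda'})$. Unnormalized induction commutes with $\operatorname{Gal}(\overline{\mathbf Q}_p/E)$, so this group fixes the coefficients of $f_\lambda$. Therefore
$$Z^\circ=\mathfrak z^\circ e_K$$
is a finitely generated $\mathfrak o$-subalgebra of the centre of $\mathcal H(K)$.

**Lemma.** *The pair $(M,\sigma)$ is small if and only if $\mathfrak z^\circ$ takes integral values at $(M,\sigma)$.*

*Proof.* The second condition says that the roots of the polynomials $f_\lambda(Y;M,\sigma)$ are integral. Equivalently, the inequality defining smallness holds for those $\lambda'\in X_*(A_M)$ which are conjugate to an element of $S$. We have to deduce it for an arbitrary $\lambda'\in X_*(A_M)$.

After conjugation, $M$ is a standard Levi subgroup and $\lambda'\in X^+$. Write $\lambda'$ as a sum of elements of $S$. The simple roots of $M$ vanish on $\lambda'$, and hence on each of these dominant summands. So the summands lie in $X_*(A_M)$. Both sides of the inequality are multiplicative on $X^+\cap X_*(A_M)$, and the result follows. ∎

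### 6.2

**Proposition.** *For every compact open subgroup $K$, the ring $\Lambda=Z^\circ\mathcal H^\circ(K)$ is a finite $Z^\circ$-module.*

*Proof.* Take $K'$ as in 1.2, and form the $\theta_\lambda$ at level $K'$. Let $\pi$ be irreducible, with cuspidal support $(M,\sigma)$. By 1.3 Proposition, every eigenvalue of $\theta_\lambda$ on $\pi^{K'}$ is a root of $f_\lambda(Y;M,\sigma)$. So $f_\lambda(\theta_\lambda)$ acts nilpotently on $\pi^{K'}$.

There is an integer $n$ with $\dim\pi^{K'}\le n$ for all irreducible $\pi$ [1]. The element $f_\lambda(\theta_\lambda)^n$ then acts as zero in every irreducible representation, and so is zero.

Thus the commuting elements $\theta_\lambda$ are integral over $\mathfrak z^\circ$, and $\mathfrak z^\circ\mathcal A(K')$ is a finite $\mathfrak z^\circ$-module. By 1.2 Proposition, $\Lambda$ is contained in a finite module over the Noetherian ring $\mathfrak z^\circ$. ∎

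### 6.3

We prove part (1). Suppose first that $K$ is a congruence subgroup. We apply 5.2 Proposition with $H=\mathcal H(K)$, $R=\mathcal H^\circ(K)$ and $A=\mathcal A(K)$.

A simple $H\otimes_E\overline{\mathbf Q}_p$-module has the form $\pi^K$, with $\pi$ irreducible. If the $\theta_\lambda$ have integral eigenvalues on it, then the cuspidal support of $\pi$ is small, by 4.2 Proposition. So $Z^\circ$ acts by integral scalars, by 6.1 Lemma. Together with 6.2, this verifies the hypotheses of 5.2, and $\Lambda$ is bounded.

For general $K$, choose a congruence subgroup $K'\subset K$. Then
$$\mathfrak z^\circ\mathcal H^\circ(K)\subset p^{-k}\,\mathfrak z^\circ\mathcal H^\circ(K')$$
for some $k$. So $\Lambda$ is bounded in $\mathcal H(K')$, and therefore in $\mathcal H(K)$, by 1.1. With 6.2, this proves (1).

### 6.4

By part (1), the $p$-adic completions of $\mathcal H^\circ(K)$ and $\Lambda$ agree after inverting $p$. Since $\Lambda$ is finite over the Noetherian ring $Z^\circ$, its completion is $\Lambda\otimes_{Z^\circ}\widehat Z^\circ$. Hence
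$$\mathcal B(K)=\mathcal H(K)\otimes_{Z^\circ}\widehat Z^\circ.$$
This is a finite module over the affinoid algebra $\widehat Z^\circ[1/p]$, so it is Noetherian. As $\widehat Z^\circ$ is flat over $Z^\circ$, it is flat over $\mathcal H(K)$.

The centre of a finite algebra commutes with flat base change. So the centre of $\mathcal B(K)$ is $Z\otimes_{Z^\circ}\widehat Z^\circ$, which is finite over $\widehat Z^\circ[1/p]$ and therefore affinoid. This proves (2).

In part (3), (a) implies (b) by definition. If (b) holds, the bounded ring $Z^\circ$ acts on $\pi^K$ by a bounded ring of scalars, which gives (c). By 6.1 Lemma, (c) is equivalent to (d). Finally, (d) implies (a), by 1.3 Proposition (2) and 1.3 Corollary. The Main Theorem is proved. ∎

### 6.5

We record two consequences. The second extends to all reductive groups the necessary condition for an invariant norm found in [12] for spherical representations and in [10] for $\mathrm{GL}_n$.

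**Corollary.** *Let $\pi$ be an irreducible smooth $\overline{\mathbf Q}_p$-representation of $G$.*

1. *If $\pi$ is locally integral, so is every irreducible representation with the same cuspidal support.*
2. *If $\pi\otimes\xi$ admits a $G$-invariant norm, then the cuspidal support of $\pi$ is small.*

*Proof.* The first assertion is immediate from part (3) of the Main Theorem. For the second, write $KgK=\bigsqcup g_iK$. For $x\in\pi^K$ and a non-zero vector $y$ of $\xi$,
$$(T_gx)\otimes y=\sum_ig_i\big(x\otimes\xi(g_i^{-1})y\big).$$
The norm of the right hand side is at most $\|g\|$ times a constant independent of $g$. So $\pi^K$ is bounded for every $K$, and part (3) applies. ∎

## References

1. I. N. Bernstein, *All reductive $p$-adic groups are tame*, Funct. Anal. Appl. **8** (1974).
2. J. Bernstein (rédigé par P. Deligne), *Le "centre" de Bernstein*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.
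3. I. N. Bernstein and A. V. Zelevinsky, *Induced representations of reductive $p$-adic groups I*, Ann. Sci. École Norm. Sup. **10** (1977).
4. C. Breuil and P. Schneider, *First steps towards $p$-adic Langlands functoriality*, J. reine angew. Math. **610** (2007).
5. W. Casselman, *Introduction to the theory of admissible representations of $p$-adic reductive groups*, notes, 1995 version.
6. J.-F. Dat, *$\nu$-tempered representations of $p$-adic groups, I: $l$-adic case*, Duke Math. J. **126** (2005).
7. J.-F. Dat, *Représentations lisses $p$-tempérées des groupes $p$-adiques*, Amer. J. Math. **131** (2009).
8. J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, *Finiteness for Hecke algebras of $p$-adic groups*, J. Amer. Math. Soc. **37** (2024); arXiv:2203.04929.
9. M. Emerton, *Jacquet modules of locally analytic representations of $p$-adic reductive groups I*, Ann. Sci. École Norm. Sup. **39** (2006).
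10. Y. Hu, *Normes invariantes et existence de filtrations admissibles*, J. reine angew. Math. **634** (2009).
11. J. C. McConnell and J. C. Robson, *Noncommutative Noetherian rings*, Wiley, 1987.
12. P. Schneider and J. Teitelbaum, *Banach–Hecke algebras and $p$-adic Galois representations*, Doc. Math., Extra Volume Coates (2006).
13. A. J. Silberger, *Introduction to harmonic analysis on reductive $p$-adic groups*, Math. Notes **23**, Princeton, 1979.
14. A. J. Silberger, *Special representations of reductive $p$-adic groups are not integrable*, Ann. of Math. **111** (1980).
15. M. Solleveld, *Parameters of Hecke algebras for Bernstein components of $p$-adic groups*, arXiv:2103.13113.
16. M. Tadić, *Geometry of dual spaces of reductive groups (non-Archimedean case)*, J. Analyse Math. **51** (1988).
17. M.-F. Vignéras, *The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group II*, Münster J. Math. **7** (2014).
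18. J.-L. Waldspurger, *La formule de Plancherel pour les groupes $p$-adiques (d'après Harish-Chandra)*, J. Inst. Math. Jussieu **2** (2003).
19. A. E. Zalesskii, *On a problem of Kaplansky*, Soviet Math. Dokl. **13** (1972).
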